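# The Asymptotic Minrank of Random Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract**

In the *index coding* problem, each of $n$ receivers wants one character of a word $x\in\mathbb F^n$, a graph $G$ records which other characters each of them already has, and a single broadcast must serve them all. The shortest *linear* broadcast has length $\mathrm{minrk}_{\mathbb F}(G)$, the *minrank* of $G$, which is at most the clique cover number $\chi(\overline G)$. For constant $p$ and constant size fields, Haviv and Langberg proved that the minrank of the random graph $G(n,p)$ is almost surely $\Omega(\sqrt n)$. Golovnev, Regev and Weinstein, and then Alon, Balla, Gishboliner, Mond and Mousset for arbitrary fields, showed that it is $\Theta(n/\log n)$.

We prove that the clique cover is asymptotically optimal.

1. If $p=n^{-o(1)}$ and $n(1-p)\to\infty$, then almost surely $G=G(n,p)$ satisfies $\mathrm{minrk}_{\mathbb F}(G)=(1+o(1))\chi(\overline G)$ for all fields $\mathbb F$ simultaneously. This is the whole range of $p$ in which the minrank is unbounded and sublinear. In particular, the minrank of $G(n,\frac12)$ over every field is $(1+o(1))\frac{n}{2\log_2 n}$, which answers a question of Alon et al.

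2. For constant $p$ and a constant size field, the two parameters almost surely differ by only $O(n/\log^2 n)$.

# 1 Introduction

An instance of *index coding* consists of a field $\mathbb F$ and a graph $G$ on the vertex set $[n]=\{1,\ldots,n\}$. A sender holds a word $x\in\mathbb F^n$. The $i$th receiver knows $x_j$ for all neighbors $j$ of $i$, and has to learn $x_i$ from a message that is sent to everybody. The problem was posed by Birk and Kol [3], and its goal is to make the message as short as possible.

One solution is always available. Partition the vertices into cliques, and send the sum of the characters in each clique. The length of this code is the clique cover number $\chi(\overline G)$. Bar-Yossef, Birk, Jayram and Kol [2] showed that the best *linear* code has length $\mathrm{minrk}_{\mathbb F}(G)$, a parameter that Haemers [9] had introduced to bound the Shannon capacity (see Definition 2.1). Thus
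$$\mathrm{minrk}_{\mathbb F}(G)\le\chi(\overline G),$$
and for specially constructed graphs the left side is far smaller than the right.

It is natural to ask whether linear algebra also helps on a typical graph. The question was raised for the random graph $G(n,p)$ by Knuth [12] in the setting of real orthogonal representations, and by Lubetzky and Stav [13] in the setting of index coding. The clique cover number of $G=G(n,p)$ is well understood. If $p=n^{-o(1)}$ and $n(1-p)\to\infty$, then almost surely (that is, with probability tending to 1)
$$\chi(\overline G)=(1+o(1))\frac{n\ln(1/p)}{2\ln(n(1-p))}.\tag{1}$$
This is due to Bollobás [4] for constant $p$, to Łuczak [14] for $p\to1$, and to Isaev and Kang [11] for $p\to0$. For constant $p$, McDiarmid [15] proved that almost surely
$$\chi(\overline G)=\frac{n}{2\log_{1/p}n-2\log_{1/p}\log_{1/p}n+O(1)}.\tag{2}$$

As for lower bounds, Haviv and Langberg [10] proved that $\mathrm{minrk}_{\mathbb F}(G(n,p))=\Omega(\sqrt n)$ almost surely when $p$ and $|\mathbb F|$ are constant. Golovnev, Regev and Weinstein [8] found the correct order of magnitude for fields of polynomial size. Alon, Balla, Gishboliner, Mond and Mousset [1] removed the restriction on the field, obtaining the following theorem.

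**Theorem 1.1** ([1]). *For every field $\mathbb F=\mathbb F(n)$ and $1/n\le p\le1$, almost surely*
$$\mathrm{minrk}_{\mathbb F}(G(n,p))\ge\frac{n\ln(1/p)}{80\ln n}.$$

They also noted that, with an unspecified constant, the bound holds for all fields simultaneously. More recently, Chen and Zhang [5] showed that the related inertia bound has order $n/\log n$ for constant $p$.

For constant $p$, Theorem 1.1 is a factor of 40 away from (1). For $\omega(1/n)\le 1-p\le n^{-1+o(1)}$ the ratio is unbounded. Alon et al. asked how close the minrank and the clique cover number really are, and specifically whether they are asymptotically equal for $G(n,\frac12)$ over $\mathbb R$. In coding terms, the question is the following.

*Can a linear index code for $G(n,p)$, over some field, beat the clique cover by a constant factor?*

## 1.1 Our Contribution

We show that the answer is no. Our main result is a lower bound that is uniform in both the edge probability and the field. We have not tried to optimize the constant 50.

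**Theorem 1.2.** *There is an absolute constant $K_0$ such that the following holds. Let $1/n\le p<1$, and suppose that $K=n\ln(1/p)$ is at least $K_0$. Then with probability at least $1-e^{-n/\ln K}$, the graph $G=G(n,p)$ satisfies*
$$\mathrm{minrk}_{\mathbb F}(G)\ge\frac{K}{2\ln K+50\ln\ln K}$$
*for every field $\mathbb F$.*

Combining this with (1) determines the minrank asymptotically.

**Theorem 1.3.** *If $p=n^{-o(1)}$ and $n(1-p)\to\infty$, then almost surely $G=G(n,p)$ satisfies, for all fields $\mathbb F$ simultaneously,*
$$\mathrm{minrk}_{\mathbb F}(G)=(1+o(1))\,\chi(\overline G)=(1+o(1))\frac{n\ln(1/p)}{2\ln(n(1-p))}.$$

If $n(1-p)$ is bounded then so is the minrank, and if $p\le n^{-\Omega(1)}$ then the minrank is $\Omega(n)$. So Theorem 1.3 covers every $p$ for which the minrank is unbounded and sublinear. This includes the range near $p=1$ in which [1] left even the order of magnitude open.

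**Constant size fields.** In the original setting of [10] we obtain the second-order term as well.

**Theorem 1.4.** *For every constant size field $\mathbb F$ and constant $p\in(0,1)$, almost surely $G=G(n,p)$ satisfies*
$$\mathrm{minrk}_{\mathbb F}(G)=\frac{n}{2\log_{1/p}n-2\log_{1/p}\log_{1/p}n+O(1)}=\chi(\overline G)-O\Big(\frac n{\log^2n}\Big).$$

**Related parameters.** Theorem 1.3 applies to every parameter that lies between a minrank and the clique cover number. One example is the least dimension of a real orthogonal representation, the subject of Knuth's question. For $G(n,\frac12)$ it is almost surely $(1+o(1))\frac n{2\log_2n}$. Two more examples are the optimal lengths of the linear *locally decodable* and *low density* index codes of [10], for every value $q\ge1$ of the query or density parameter.

**Techniques.** We follow the strategy of Golovnev et al. [8]. They pass to a principal submatrix that has a sparse row basis and a sparse column basis, observe that these bases determine it, and apply a union bound. Three further steps lead to the sharp constant.

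First, we choose the two bases together, using Edmonds' matroid intersection theorem [7]. This saves a factor of 2 and is enough for constant size fields.

Second, over large fields the entries of the bases cannot be enumerated. Alon et al. [1] instead count zero-patterns by the theorem of Rónyai, Babai and Ganapathy [17], which costs a power of $n$ per entry and so loses the constant. We count only patterns that are far from one another. Such patterns are separated by determinants that vanish to high order, and this strengthens the linear independence argument of [17], in the spirit of the method of multiplicities (see, e.g., [6]). To treat all fields at once we use a pigeonhole argument of Nelson [16].

Third, we measure the distance between patterns on a random sample of pairs. This is a version of the double sampling method of Vapnik and Chervonenkis [19], and it allows $p$ to be close to 1.

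## 1.2 Outline

Section 2 fixes notation and collects the tools we need. Section 3 finds a well-behaved principal submatrix in every matrix of low rank, and Section 4 deduces Theorem 1.4. Section 5 bounds the number of far-apart zero-patterns. Theorems 1.2 and 1.3 are proved in Section 6. We end with open questions in Section 7.

# 2 Preliminaries

All graphs are simple and undirected. In $G(n,p)$ each pair of vertices of $[n]$ is an edge independently with probability $p$.

**Definition 2.1.** *A matrix $M\in\mathbb F^{n\times n}$* represents *a graph $G$ on $[n]$ if its diagonal entries are nonzero and $M_{uv}=0$ for all distinct nonadjacent $u,v$. The* minrank *$\mathrm{minrk}_{\mathbb F}(G)$ is the least rank of such a matrix.*

We call a square matrix *normalized* if all its diagonal entries are 1. By scaling rows, the minrank is always attained by a normalized matrix. We write $M[R,C]$ for the submatrix with rows $R$ and columns $C$, and $M[U]$ for $M[U,U]$. Submatrices keep their original indices. The empty matrix has rank 0.

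For a normalized matrix $M$ indexed by $U$, let $H(M)$ be the graph on $U$ in which distinct $u,v$ are adjacent if $M_{uv}\ne0$ or $M_{vu}\ne0$. If $M$ represents $G$, then $H(M[U'])$ is a subgraph of $G$ for every $U'$. An independent set of $H(M)$ indexes an identity submatrix. So by Turán's theorem, if $H(M)$ has average degree $d$, then
$$\operatorname{rank}M\ge\frac{|U|}{d+1}.\tag{3}$$

The next definition records the positions of the nonzero entries in a pair of bases.

**Definition 2.2.** *Let $M$ be a normalized matrix indexed by $U$. A* frame *of $M$ is a tuple $(U,I,J,B)$, where $I$ indexes a basis of the rows of $M$, $J$ indexes a basis of its columns, and*
$$B=\{(i,v): i\in I\cup J,\ v\text{ is adjacent to }i\text{ in }H(M)\}.$$

The following standard fact is also the starting point of [8].

**Claim 2.3.** *If $(U,I,J,B)$ is a frame of $M$, then $M[I,J]$ is invertible and*
$$M=M[U,J]\cdot M[I,J]^{-1}\cdot M[I,U].$$
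*In particular, $M$ is determined by the frame and by the entries $M_{iv}$ and $M_{vi}$ with $(i,v)\in B$.*

**Proof:** Write $M=W\cdot M[I,U]$ for some matrix $W$. Restricting to the columns in $J$ gives $M[U,J]=W\cdot M[I,J]$. The left side has rank $|J|=|I|$, so $M[I,J]$ is invertible and $W=M[U,J]\cdot M[I,J]^{-1}$. ∎

We use the following form of the matroid intersection theorem.

**Theorem 2.4** ([7]). *Let $\rho_1,\rho_2$ be the rank functions of two matroids on a finite set $U$. Suppose that $\xi\in\mathbb R_{\ge0}^U$ satisfies $\sum_{v\in A}\xi_v\le\min(\rho_1(A),\rho_2(A))$ for all $A\subseteq U$. Then $\xi$ is a convex combination of indicator vectors of sets that are independent in both matroids.*

Recall that if a matroid has rank function $\rho$, then its dual has rank function $A\mapsto|A|-\rho(U)+\rho(U\setminus A)$. The independent sets of the dual are the complements of the spanning sets.

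Finally, for reals $0<N\le Z$, a set of size at most $Z$ has at most
$$(eZ/N)^N\tag{4}$$
subsets of size at most $N$. Indeed, their number times $(N/Z)^N$ is at most $(1+N/Z)^Z\le e^N$.

# 3 Balanced Submatrices

In this section we show that a matrix of low rank has a large principal submatrix with a small frame. The example to keep in mind is a block diagonal matrix with all-ones blocks of size $t$. One vertex from each block gives both a row basis and a column basis, and these vertices carry a $1/t$ fraction of the sum of the degrees. The following property guarantees the same saving in general.

**Definition 3.1.** *A normalized matrix $M$ indexed by a nonempty set $U$ is* $t$-balanced *if for every $A\subseteq U$,*
$$\operatorname{rank}M[U\setminus A]\ge\operatorname{rank}M-|A|/t.$$

**Lemma 3.2.** *Let $t\ge2$, let $M$ be a $t$-balanced matrix indexed by a set $U$ of size $m$, and write the number of edges of $H(M)$ as $tN/2$. Then*

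1. *$\operatorname{rank}M\le m/t$,*
2. *$N\ge(1-1/t)m\ge m/2$, and*
3. *$M$ has a frame $(U,I,J,B)$ with $|B|\le N$.*

**Proof:** Item 1 is the case $A=U$ of the definition. By Item 1 and (3), the average degree $tN/m$ is at least $t-1$, which gives Item 2.

For Item 3, consider the two matroids on $U$ defined by the rows and by the columns of $M$. Let $\rho$ be the rank function of either one. Then $\rho(U)=\operatorname{rank}M$ and $\rho(U\setminus A)\ge\operatorname{rank}M[U\setminus A]$. Hence
$$|A|-\rho(U)+\rho(U\setminus A)\ge(1-1/t)|A|\qquad\text{for all }A\subseteq U.$$
Apply Theorem 2.4 to the two dual matroids and to the vector all of whose entries are $1-1/t$. Taking complements, we obtain a random set $S\subseteq U$ that always spans both the rows and the columns, and that contains each vertex with probability $1/t$.

The expected sum of the degrees of the vertices of $S$ in $H(M)$ is $N$. Fix an outcome for which the sum is at most $N$, and choose a row basis $I$ and a column basis $J$ inside $S$. Then $|B|$, which is the sum of the degrees over $I\cup J$, is at most $N$. ∎

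A balanced submatrix is easy to find: any nonempty $U$ that maximizes $|U|-t\operatorname{rank}M[U]$ gives one. For arbitrary fields we also need the maximum degree to be close to the average degree. We achieve this by adding a penalty to the maximized quantity.

**Lemma 3.3.** *Let $t,w\ge2$ satisfy $n/t\le e^w$, and let $M$ be a normalized $n\times n$ matrix of rank at most $(1-2/w)n/t$. Then there are a set $U\subseteq[n]$ and a number $\Delta=2^jt<2n$, with $j$ a positive integer, such that*

1. *$|U|\ge n/w$ and $M[U]$ is $t$-balanced,*
2. *$H(M[U])$ has maximum degree at most $\Delta-1$, and*
3. *$H(M[U])$ has at least $n\Delta/(16w^2)$ edges.*

**Proof:** Call a pair $(U,j)$ *feasible* if $j\ge0$ is an integer and all degrees in $H(M[U])$ are at most $2^jt-1$. Choose a feasible pair that maximizes
$$\Phi(U,j)=|U|-t\operatorname{rank}M[U]-\frac{jn}{2w^2}.$$
Since $M\ne0$, we have $n/t>1$. The pair $([n],\lceil\log_2(n/t)\rceil)$ is feasible, and its second entry is at most $2w$. So the maximum is at least $2n/w-n/w=n/w$, and in particular $|U|\ge n/w$.

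For every $A\subseteq U$ the pair $(U\setminus A,j)$ is feasible. The inequality $\Phi(U\setminus A,j)\le\Phi(U,j)$ says exactly that $M[U]$ is $t$-balanced. If $j=0$, then (3) gives $\operatorname{rank}M[U]\ge|U|/t$ and hence $\Phi(U,j)\le0$, a contradiction. Thus $j\ge1$, and $\Delta=2^jt\ge4$.

Now let $A$ be the set of vertices of degree greater than $\Delta/2-1$ in $H(M[U])$. The pair $(U\setminus A,j-1)$ is feasible, so
$$\Phi(U,j)\ge\Phi(U\setminus A,j-1)\ge\Phi(U,j)-|A|+\frac n{2w^2}.$$
Therefore $|A|\ge n/(2w^2)$. Every vertex of $A$ has degree at least $\Delta/4$, which gives Item 3. Since $A$ is nonempty, we also have $\Delta<2n$. ∎

# 4 The Bound for Constant Size Fields

In this section we prove Theorem 1.4. The proof also shows where the constant comes from. A balanced matrix with $tN/2$ edges fits the random graph with probability $p^{tN/2}$, and there are roughly $(n/t)^N$ such matrices. These two quantities cancel when $p^{-t/2}\approx n/t$, which is when $t$ is about the size of the cliques in an optimal cover.

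**Proof of Theorem 1.4:** By (2), only the lower bound needs proof. Put
$$t=2\log_{1/p}n-2\log_{1/p}\log_{1/p}n+c,$$
where the constant $c=c(p,|\mathbb F|)$ will be chosen later, and let $n$ be large.

Suppose that $G$ is represented by a normalized matrix $M$ of rank at most $(1-1/t)n/t$. Choose $U$ to maximize $|U|-t\operatorname{rank}M[U]$. The maximum is at least $n/t$. So $G$ contains the graph of a $t$-balanced matrix indexed by a set of size $m\ge n/t$.

Fix $m\ge n/t$ and $N$, and let us count the $t$-balanced matrices over $\mathbb F$ that are indexed by an $m$-subset of $[n]$ and whose graph has $tN/2$ edges. By Lemma 3.2, we may assume that $m\le N+m/t$ and $m\le2N$, and each such matrix has a frame with $|I|=|J|\le m/t$ and $|B|\le N$. The number of choices for $U$ is at most
$$\Big(\frac{en}m\Big)^m\le e^m\Big(\frac nm\Big)^Nt^{m/t}\le e^{2m}\Big(\frac nm\Big)^N.$$
There are at most $4^m$ choices for $I$ and $J$. By (4) with $Z=2m^2/t$, there are at most $(4em/t)^N$ choices for $B$. By Claim 2.3, a frame belongs to at most $|\mathbb F|^{2N}$ matrices. The total is at most $(c_0n/t)^N$, where $c_0=64e^5|\mathbb F|^2$.

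The graph of each of these matrices is contained in $G(n,p)$ with probability $p^{tN/2}$. Since $t\ge\log_{1/p}n$, we have
$$\frac{c_0n}t\cdot p^{t/2}=\frac{c_0\,p^{c/2}\log_{1/p}n}{t}\le c_0\,p^{c/2}\le\frac12$$
for a suitable $c$. There are at most $n^3$ pairs $(m,N)$, and $N\ge n/(2t)$ in each. So the probability that $M$ exists is at most $n^32^{-n/(2t)}=o(1)$. Hence almost surely
$$\mathrm{minrk}_{\mathbb F}(G)>(1-1/t)\,n/t\ge n/(t+2).$$
∎

# 5 Packing Zero-Patterns

In this section we find a substitute for the factor $|\mathbb F|^{2N}$ above. We fix a frame and bound the number of matrices with this frame whose zero-patterns are far apart. Distance is measured on lists of positions, defined as follows.

**Definition 5.1.** *A* list *on $U$ is a nonempty finite sequence of ordered pairs of distinct elements of $U$, with repetitions allowed. It is* $\sigma$-spread *if no element of $U$ is the second coordinate of more than a $\sigma$ fraction of its entries. A matrix $M$* vanishes *at an entry $(u,v)$ if $M_{uv}=0$.*

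**Lemma 5.2.** *Let $n\ge3$, $\varepsilon\in(0,1)$, $\Delta\ge1$ and $\sigma\ge1/n$. Let $M_1,\ldots,M_L$ be normalized matrices over arbitrary fields $\mathbb F_1,\ldots,\mathbb F_L$, each with at most $\Delta$ nonzero entries in a row. Assume that they have a common frame $(U,I,J,B)$ with $U\subseteq[n]$, $|I|=|J|=k$ and $|B|\le N$. Let $Q_1,\ldots,Q_L$ be $\sigma$-spread lists on $U$ such that*

1. *$M_a$ vanishes at no entry of $Q_a$, and*
2. *for all $a<b$, $M_b$ vanishes at no less than an $\varepsilon$ fraction of the entries of $Q_a$.*

*Then*
$$L\le\frac{35n^4}\varepsilon\Big(\frac{11}\varepsilon\Big)^N\Big(1+\frac{60k\Delta\sigma}{\varepsilon^2}\Big)^N.$$

The idea is to view each $M_a$ as a point $z_a$, and to construct a polynomial $g_a$ that is nonzero at $z_a$ and vanishes at all later points. The argument of [17] would then bound $L$ in terms of the degree of $g_a$. We arrange for $g_a$ to vanish to high order, and then only the ratio between the degree and the order matters. The variables come in two groups, and the ratio is large for only one of them. This is why the last factor has exponent $N$ rather than $2N$, which is essential in Section 6.

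For the rest of the section we keep the assumptions of the lemma. They imply that the matrices $M_a$ have distinct zero-patterns, so $L\le2^{n^2}$.

Define a symbolic matrix $X$ with rows $U$ and columns $J$, and a symbolic matrix $Y$ with rows $I$ and columns $U$, by
$$X_{vj}=\begin{cases}1&v=j,\\x_{jv}&(j,v)\in B,\\0&\text{otherwise,}\end{cases}\qquad Y_{iv}=\begin{cases}1&v=i,\\y_{iv}&(i,v)\in B,\\0&\text{otherwise.}\end{cases}$$
There are at most $N$ variables in each of the groups $x$ and $y$. For every $a$ there is a point $z_a$, with coordinates in $\mathbb F_a$, at which $X=M_a[U,J]$ and $Y=M_a[I,U]$.

For $g\in\mathbb Z[x,y]$, let $\operatorname{ord}_a(g)$ be the order of vanishing at $z_a$ of the image of $g$ in $\mathbb F_a[x,y]$. This is the lowest degree of a term in its expansion around $z_a$, or $\infty$ if the image is zero. The order of a product is the sum of the orders, and the order of a sum is at least their minimum. If the image is nonzero, then the order is at most the degree.

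For two sequences $R,C$ of elements of $U$ of the same length $\ell\ge0$, define
$$P_{R,C}=\det\begin{pmatrix}Y[I,J]&Y[I,C]\\X[R,J]&0\end{pmatrix}\in\mathbb Z[x,y].$$
This polynomial has degree at most $\ell$ in $x$ and at most $k$ in $y$.

**Claim 5.3.** *For every $a$, we have $\operatorname{ord}_a(P_{R,C})\ge\ell-\operatorname{rank}M_a[R,C]$. If $M_a[R,C]$ is nonsingular, then $\operatorname{ord}_a(P_{R,C})=0$.*

**Proof:** Evaluate the block matrix at $z_a$. By Claim 2.3, its upper left block is invertible, and the Schur complement of that block is $-M_a[R,C]$. So its corank is $h=\ell-\operatorname{rank}M_a[R,C]$. If $h=0$, the determinant is nonzero at $z_a$.

In general, multiply the symbolic matrix on the left by an invertible matrix over $\mathbb F_a$ so that $h$ of its rows vanish at $z_a$. Every term of the resulting determinant has $h$ factors that vanish at $z_a$. ∎

Now set
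$$r=\Big\lceil\frac\varepsilon{6\Delta\sigma}\Big\rceil\le n,\qquad T=\Big\lceil\frac{16n^2}\varepsilon\Big\rceil.$$

**Claim 5.4.** *For every $a$ there is a polynomial $g_a\in\mathbb Z[x,y]$ such that*

1. *$g_a$ has degree at most $rT$ in $x$ and at most $kT$ in $y$,*
2. *the absolute values of its coefficients sum to at most $(2n)^{2nT}$, and*
3. *$\operatorname{ord}_a(g_a)=0$, and $\operatorname{ord}_b(g_a)\ge\varepsilon rT/4$ for every $b>a$.*

**Proof:** Sample entries $(u_1,v_1),\ldots,(u_r,v_r)$ of $Q_a$ uniformly and independently. For $i\ne j$ and every $b$,
$$\Pr[(M_b)_{u_iv_j}\ne0]\le\Delta\sigma.\tag{5}$$
Indeed, given $u_i$, at most $\Delta$ values of $v_j$ give a nonzero entry, and each of them has probability at most $\sigma$.

*Keep* an index $i$ if $(M_a)_{u_iv_j}=(M_a)_{u_jv_i}=0$ for all $j\ne i$. Let $R$ and $C$ be the sequences of the $u_i$ and of the $v_i$ over the kept indices. Then $M_a[R,C]$ is diagonal and nonsingular, so $\operatorname{ord}_a(P_{R,C})=0$.

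Fix $b>a$. Call $i$ *good* if it is kept and $(M_b)_{u_iv_j}=0$ for all $j$, including $j=i$. By (5) and the second assumption of the lemma, $i$ is good with probability at least
$$\varepsilon-3(r-1)\Delta\sigma\ge\varepsilon/2.$$
Every good index gives a zero row of $M_b[R,C]$. By Claim 5.3, $\operatorname{ord}_b(P_{R,C})$ is at least the number of good indices. This number lies in $[0,r]$ and has expectation at least $\varepsilon r/2$.

Let $g_a$ be the product of $T$ independent copies of $P_{R,C}$. By the Chernoff bound, applied to the numbers of good indices divided by $r$,
$$\Pr[\operatorname{ord}_b(g_a)<\varepsilon rT/4]\le e^{-\varepsilon T/16}\le e^{-n^2}.$$
There are at most $2^{n^2}$ values of $b$, so some outcome satisfies Item 3. Items 1 and 2 hold for all outcomes, since each factor is a determinant of order at most $2n$ whose entries are 0, 1 or single variables. ∎

**Proof of Lemma 5.2:** Let $\mu=\lfloor\varepsilon rT/9\rfloor$. Since $\varepsilon rT\ge16n^2\ge90$, we have $\mu\ge\varepsilon rT/10$. Also $2\mu<\varepsilon rT/4$.

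Let $\mathcal D$ be the set of monomials of degree at most $\mu$ in $x$ and at most $\mu$ in $y$. Let $\mathcal D'$ be the set of monomials of degree at most $\mu+rT$ in $x$ and at most $\mu+kT$ in $y$. For all integers $d,h\ge0$,
$$\binom{\mu+d+h}h\Big/\binom{\mu+h}h=\prod_{i=1}^h\frac{\mu+d+i}{\mu+i}\le\Big(1+\frac d\mu\Big)^h.$$
Applying this to each group of variables gives
$$\frac{|\mathcal D'|}{|\mathcal D|}\le\Big(1+\frac{rT}\mu\Big)^N\Big(1+\frac{kT}\mu\Big)^N\le\Big(\frac{11}\varepsilon\Big)^N\Big(1+\frac{60k\Delta\sigma}{\varepsilon^2}\Big)^N.\tag{6}$$

Consider the polynomials $\sum_{a=1}^Lf_ag_a$, where each $f_a$ is the sum of a subset of $\mathcal D$. We claim that these $2^{L|\mathcal D|}$ polynomials are distinct. Otherwise, subtracting two of them gives an identity
$$\sum_{a=1}^L h_ag_a=0$$
in $\mathbb Z[x,y]$, where the $h_a$ have coefficients in $\{0,\pm1\}$, have total degree at most $2\mu$, and are not all zero.

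Let $b$ be the largest index with $h_b\ne0$. The image of $h_b$ in $\mathbb F_b[x,y]$ is nonzero, whatever the characteristic. Hence $\operatorname{ord}_b(h_bg_b)=\operatorname{ord}_b(h_b)\le2\mu$. On the other hand, $h_bg_b=-\sum_{a<b}h_ag_a$ has order at least $\varepsilon rT/4>2\mu$ at $z_b$. This contradiction proves the claim.

Each of the sums is supported on $\mathcal D'$ and has integer coefficients of absolute value at most $L(2n)^{2nT}$. Therefore
$$2^{L|\mathcal D|}\le\big(3\cdot2^{n^2}(2n)^{2nT}\big)^{|\mathcal D'|}.$$
Taking logarithms and using $T\le17n^2/\varepsilon$ and $\log_2(2n)\le n$, we get
$$L\le\frac{|\mathcal D'|}{|\mathcal D|}\big(2+n^2+2nT\log_2(2n)\big)\le\frac{|\mathcal D'|}{|\mathcal D|}\cdot\frac{35n^4}\varepsilon.$$
The lemma now follows from (6). ∎

# 6 The Bound for Arbitrary Fields

In this section we prove Theorems 1.2 and 1.3. Up to lower order factors, there are $(n/\Delta)^N$ frames for matrices of maximum degree $\Delta$, and Lemma 5.2 gives $(\Delta/t)^N$ representatives for each frame. The product is $(n/t)^N$, just as in Section 4.

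A representative only approximates the other matrices with its frame. When $p$ is close to 1, the error in this approximation could hide all the non-edges of $G$. We therefore measure the error on a random sample of pairs that contains the non-edges and is not much larger than they are.

## 6.1 The Sampling Procedure

Let $n,p,K$ be as in Theorem 1.2, and put
$$\lambda=\ln\frac1p,\qquad w=\ln K,\qquad t=\frac{2w+40\ln w}\lambda,\qquad\varepsilon=\frac1{w^3},\qquad\sigma=\frac{64w^3}n.$$
Since $K=\lambda n\le n\ln n$, we have $w\le2\ln n$. By taking $K_0$ large, we may assume throughout that both $w$ and $n$ exceed any given absolute constant.

Note that $n/t\le e^w/w$. Also $t\ge2$. This is clear if $\lambda\le1$, and otherwise it follows from $w\ge\ln n\ge\lambda$.

Call a graph $G$ on $[n]$ *bad* if $\mathrm{minrk}_{\mathbb F}(G)\le(1-2/w)n/t$ for some field $\mathbb F$. We will show that $G(n,p)$ is bad with probability at most $e^{-n/w}$.

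We generate the random graph as follows. Independently on each unordered pair of vertices, place a Poisson number of *marks* with mean $(w+1)\lambda$. Color each mark independently, red with probability $1/(w+1)$ and blue otherwise. The numbers of red and blue marks on the pairs are then independent Poisson variables with means $\lambda$ and $w\lambda$. Let $G$ consist of the pairs that carry no red mark. Then $G$ is distributed as $G(n,p)$, and it is independent of the numbers of blue marks.

A *type* is a tuple $\tau=(\Delta,N,U,I,J,B)$ such that

- $\Delta=2^jt<2n$ for a positive integer $j$,
- $tN/2$ is an integer between $n\Delta/(16w^2)$ and $n^2/2$,
- $U\subseteq[n]$ and $n/w\le|U|\le2N$,
- $I,J\subseteq U$ and $|I|=|J|\le n/t$, and
- $B\subseteq(I\cup J)\times U$ and $|B|\le N$.

For such a type, put
$$\nu=\lambda tN/2=(w+20\ln w)N,\qquad s=\lceil(w-2)\nu\rceil.$$
A *candidate* of type $\tau$ is a pair $(M,Q)$ with the following properties.

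- $M$ is a normalized matrix over some field, with frame $(U,I,J,B)$ and with at most $\Delta$ nonzero entries in a row.
- $Q$ is a $\sigma$-spread list on $U$, obtained by choosing $s$ distinct marks and orienting the pair that carries each of them. We regard the chosen marks as part of $Q$.
- $M$ vanishes at no entry of $Q$.

The candidates depend on the marks but not on their colors. For each type, and before looking at the colors, we select candidates $(M_1,Q_1),(M_2,Q_2),\ldots$ greedily. A candidate $(M,Q)$ may be appended if, for every list $Q_a$ already selected, $M$ vanishes at no fewer than $\varepsilon s$ entries of $Q_a$. By Lemma 5.2 with $k\le n/t$, the number of selected candidates is at most
$$35n^4w^3\,(11w^3)^N\Big(1+\frac{3840w^9\Delta}t\Big)^N\le35n^4w^3\Big(\frac{w^{13}\Delta}t\Big)^N.\tag{7}$$
When the selection stops, we have the following covering property:

$(\ast)$ *For every candidate $(M,Q)$ of type $\tau$, there is a selected list $Q_a$ of type $\tau$ such that $M$ vanishes at fewer than $\varepsilon s$ of its entries.*

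Let $\mathcal E$ be the event that for some type, some selected list has fewer than $\varepsilon s$ red marks.

## 6.2 The Analysis

We first show that $\mathcal E$ is unlikely, and then that it is likely whenever $G$ is bad.

**Lemma 6.1.** $\Pr[\mathcal E]\le\frac12e^{-n/w}$.

**Proof:** Condition on the uncolored marks, which fixes the selected lists. The number $W$ of red marks in a selected list is binomial with parameters $s$ and $1/(w+1)$. By Markov's inequality applied to $w^{-W}$,
$$\Pr[W<\varepsilon s]\le\exp\Big(\varepsilon s\ln w-\frac{s(1-1/w)}{w+1}\Big)\le\exp\Big(-\frac sw\Big(1-\frac3w\Big)\Big)\le\exp\Big(-\Big(1-\frac5w\Big)\nu\Big).$$
Since $(1-5/w)(w+20\ln w)\ge w+20\ln w-6$, this gives
$$\Pr[W<\varepsilon s]\le\big(e^{6-w}w^{-20}\big)^N.\tag{8}$$

Next fix $\Delta$ and $N$, and count the types. The number of choices for $(U,I,J)$ is at most
$$\sum_{n/w\le m\le\min(n,2N)}\binom nm4^m\le n(4ew)^{2N}\le nw^{3N}.$$
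The set $(I\cup J)\times U$ has size at most $Z=2n^2/t$, and $n\Delta/(8w^2t)\le N\le Z$. By (4), the number of choices for $B$ is at most
$$\Big(\frac{16ew^2n}\Delta\Big)^N\le\Big(\frac{w^3n}\Delta\Big)^N.$$
Multiplying these two counts by (7) and (8), and using $n/t\le e^w/w$, we see that the given $\Delta$ and $N$ contribute at most
$$35n^5w^3\Big(\frac{w^{19}n}t\cdot e^{6-w}w^{-20}\Big)^N\le35n^5w^3\Big(\frac{e^6}{w^2}\Big)^N\le35n^5w^3\,w^{-N}$$
to the probability of $\mathcal E$.

There are at most $n^3$ pairs $(\Delta,N)$, and $N\ge n/(2w)$ in every type. Since $w$ and $n$ are large and $w\le2\ln n$,
$$\Pr[\mathcal E]\le35n^8w^3\,w^{-n/(2w)}\le\tfrac12e^{-n/w}.$$
∎

**Lemma 6.2.** *For every bad graph $G_0$, we have $\Pr[\mathcal E\mid G=G_0]\ge\frac12$.*

**Proof:** Take a normalized matrix of rank at most $(1-2/w)n/t$ that represents $G_0$ over some field. Apply Lemma 3.3 to it, and let $M$ be the resulting principal submatrix and $\Delta$ the resulting degree bound. Write the number of edges of $H(M)$ as $tN/2$. Lemma 3.2 gives a frame of $M$ which, together with $\Delta$ and $N$, forms a type $\tau$. All these choices depend only on $G_0$.

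Orient each edge of $H(M)$ as a pair $(u,v)$ with $M_{uv}\ne0$. Let $Z_v$ be the number of blue marks on the edges oriented into $v$. Conditioned on $G=G_0$, the $Z_v$ are independent Poisson variables with
$$\mathbb EZ_v\le w\lambda\Delta,\qquad\sum_v\mathbb EZ_v=w\nu.$$
Let $\kappa=\lceil w^2\lambda\Delta\rceil$ and $S=\sum_v\min(Z_v,\kappa)$.

Every nonnegative integer $z$ satisfies $\min(z,\kappa)\ge z-z(z-1)/\kappa$. Hence
$$\mathbb E\min(Z_v,\kappa)\ge\mathbb EZ_v-\frac{(\mathbb EZ_v)^2}\kappa\ge\Big(1-\frac1w\Big)\mathbb EZ_v,$$
and so $\mathbb ES\ge(w-1)\nu$. Truncation does not increase variance, so $\operatorname{Var}S\le w\nu$. By Chebyshev's inequality,
$$\Pr[S<(w-2)\nu]\le\frac w\nu\le\frac1N\le\frac12.$$
Thus $S\ge s$ with probability at least $\frac12$. It remains to show that $\mathcal E$ holds in this case.

If $S\ge s$, we can form a list $Q$ from $s$ blue marks on the oriented edges of $H(M)$, using each vertex at most $\kappa$ times as a second coordinate. Since $\nu\ge\lambda n\Delta/(16w^2)$ and $s\ge w\nu/2$, we have
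$$\sigma s\ge2w^2\lambda\Delta\ge\kappa.$$
So $Q$ is $\sigma$-spread, and $(M,Q)$ is a candidate of type $\tau$.

By $(\ast)$, there is a selected list $Q_a$ such that $M$ vanishes at fewer than $\varepsilon s$ of its entries. A red mark lies on a non-edge of $G_0$, where $M$ vanishes in both orientations. Therefore $Q_a$ has fewer than $\varepsilon s$ red marks, and $\mathcal E$ holds. ∎

**Proof of Theorem 1.2:** By Lemmas 6.1 and 6.2,
$$\Pr[G\text{ is bad}]\le2\Pr[\mathcal E]\le e^{-n/w}.$$
If $G$ is not bad, then for every field $\mathbb F$,
$$\mathrm{minrk}_{\mathbb F}(G)>\Big(1-\frac2w\Big)\frac K{2w+40\ln w}\ge\frac K{2w+50\ln w}.$$
∎

**Proof of Theorem 1.3:** We have $p\ge1/n$ for large $n$, and $K\ge n(1-p)\to\infty$. Moreover, $\ln K=(1+o(1))\ln(n(1-p))$. To see this, note that $K\le2n(1-p)$ when $p\ge\frac12$, while for $p<\frac12$ both logarithms equal $\ln n+O(\ln\ln n)$. So the lower bound of Theorem 1.2, which holds almost surely, matches the upper bound given by (1). ∎

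# 7 Concluding Remarks and Open Questions

We have shown that, whenever the minrank of $G(n,p)$ is unbounded and sublinear, no linear index code over any field is asymptotically shorter than the clique cover code. Several questions remain.

The most important one, due to Lubetzky and Stav [13], concerns general index codes. Our proofs rely on linearity and give no lower bound for non-linear codes, or for linear codes that work on long blocks. It would be very interesting to know whether such codes can beat the clique cover on $G(n,\frac12)$.

For $p=n^{-\alpha}$ with a constant $\alpha\in(0,1)$, Theorem 1.2 gives the lower bound $(1-o(1))\alpha n/2$. If $2/\alpha$ is not an integer, the clique cover number is $(1+o(1))n/\lfloor2/\alpha\rfloor$ (see [18]). The two bounds are within a factor of $1+O(\alpha)$, but we do not know the exact constant in this range.

For constant $p$ and arbitrary fields, our results bound the difference between the clique cover number and the minrank by $O(n\log\log n/\log^2n)$. We do not know whether the bound $O(n/\log^2n)$ of Theorem 1.4 holds for all fields. Finally, the saving in Lemma 3.2 uses the fact that the entries $M_{uv}$ and $M_{vu}$ correspond to the same edge. It does not give the sharp constant for the directed random graphs studied in [8].

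# References

[1] N. Alon, I. Balla, L. Gishboliner, A. Mond, and F. Mousset. The minrank of random graphs over arbitrary fields. *Israel J. Math.*, 235, 2020. arXiv:1809.01873.

[2] Z. Bar-Yossef, Y. Birk, T. S. Jayram, and T. Kol. Index coding with side information. In *FOCS*, 2006.

[3] Y. Birk and T. Kol. Coding on demand by an informed source (ISCOD) for efficient broadcast of different supplemental data to caching clients. *IEEE Trans. Inform. Theory*, 52, 2006.

[4] B. Bollobás. The chromatic number of random graphs. *Combinatorica*, 8, 1988.

[5] Z. Chen and X.-D. Zhang. The order of the inertia bound for random graphs. arXiv:2611.27000, 2026.

[6] Z. Dvir, S. Kopparty, S. Saraf, and M. Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. *SIAM J. Comput.*, 42, 2013.

[7] J. Edmonds. Submodular functions, matroids, and certain polyhedra. In *Combinatorial Structures and Their Applications*. Gordon and Breach, 1970.

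[8] A. Golovnev, O. Regev, and O. Weinstein. The minrank of random graphs. *IEEE Trans. Inform. Theory*, 64, 2018. arXiv:1607.04842.

[9] W. Haemers. On some problems of Lovász concerning the Shannon capacity of a graph. *IEEE Trans. Inform. Theory*, 25, 1979.

[10] I. Haviv and M. Langberg. On linear index coding for random graphs. In *ISIT*, 2012. arXiv:1107.0390.

[11] M. Isaev and M. Kang. On the chromatic number in the stochastic block model. arXiv:2109.00737, 2021.

[12] D. E. Knuth. The sandwich theorem. *Electron. J. Combin.*, 1, 1994.

[13] E. Lubetzky and U. Stav. Non-linear index coding outperforming the linear optimum. In *FOCS*, 2007. arXiv:0806.1919.

[14] T. Łuczak. The chromatic number of random graphs. *Combinatorica*, 11, 1991.

[15] C. McDiarmid. On the chromatic number of random graphs. *Random Structures Algorithms*, 1, 1990.

[16] P. Nelson. Almost all matroids are nonrepresentable. *Bull. London Math. Soc.*, 50, 2018.

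[17] L. Rónyai, L. Babai, and M. K. Ganapathy. On the number of zero-patterns of a sequence of polynomials. *J. Amer. Math. Soc.*, 14, 2001.

[18] E. Surya and L. Warnke. On the concentration of the chromatic number of random graphs. arXiv:2201.00906, 2022.

[19] V. N. Vapnik and A. Ya. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. *Theory Probab. Appl.*, 16, 1971.
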